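\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand\bA{{\mathbb A}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cV{{\mathcal V}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fc{{\mathfrak c}}
\newcommand\fm{{\mathfrak m}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Fr{\operatorname{Fr}}
\newcommand\Pic{\operatorname{Pic}}
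\newcommand\Proj{\operatorname{Proj}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\mult{\operatorname{mult}}
\newcommand\pr{\operatorname{pr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\vol{\operatorname{vol}}

\title[Conjecture K in positive characteristic]
{Ueno's Conjecture K for varieties of numerical dimension zero
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Albanese morphism of a smooth projective variety of
numerical dimension zero in positive characteristic is birationally a
homogeneous fiber bundle, which becomes a product after an isogeny.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Ueno's Conjecture K (see \cite{Ue}) makes three predictions about the
Albanese morphism of a complex projective manifold of Kodaira
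dimension zero: it is surjective with connected fibers, its general
fiber has Kodaira dimension zero, and it becomes birationally a
product after an isogeny. In positive characteristic and arbitrary
dimension, the product structure is known for varieties having a
minimal model with strongly $F$-regular singularities. Here we
establish it for all smooth projective varieties of numerical
dimension zero, in every characteristic $p>0$. No minimal model is
assumed or constructed.

\smallskip

The product structure will come from a group action. By a theorem of
Nishi and Matsumura (see \cite{Ma}), \emph{an abelian variety $B$
acting faithfully on a smooth variety acts on its Albanese variety $A$
by translations, and the resulting homomorphism $B\to A$ has a finite
kernel}. If $\dim B=\dim A$, then the Albanese morphism is trivialized
by the isogeny $B\to A$. So the problem is to produce enough
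birational automorphisms.

\smallskip

In characteristic zero, the first two predictions are theorems of
Kawamata \cite{Ka1} and Cao--P\u{a}un \cite{CP}. Kawamata also
obtained the product structure for varieties with canonical
singularities and numerically trivial canonical class, see
\cite[Sec.~8]{Ka2}. Together with the minimal models of \cite{Dr},
this covers numerical dimension zero. These proofs rely on Hodge
theory or analysis, and on the minimal model program.

\smallskip

In characteristic $p$, the fibers may be singular or non-reduced, and
the isogeny must be allowed to be inseparable (Example
\ref{ex:wild}). Surfaces were treated by Bombieri and Mumford
\cite{BM}, and threefolds with numerically trivial canonical class are
studied in \cite{CWZ}. In arbitrary dimension, there are results for
varieties of maximal Albanese dimension \cite{HPZ}, and results under
assumptions on the Frobenius action or on the singularities of the
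fibers \cite{HP,PZ,Ej}. Ejiri and Patakfalvi \cite{EP} proved
surjectivity for strongly $F$-regular varieties with nef anticanonical
class. The closest result to ours is due to Fan and Zhang
\cite[Thm.~1.1]{FZ}. It implies that \emph{a strongly $F$-regular
projective variety whose canonical class is numerically trivial, of
Cartier index prime to $p$, has torsion canonical class and becomes a
product after an isogeny of its Albanese variety}.

\smallskip

Two difficulties separate this from the birational statement. Minimal
models are not available in arbitrary dimension, and those that exist
need not be $F$-regular, or even $F$-pure (Example \ref{ex:sextic}).

\smallskip

Throughout, $k$ is an algebraically closed field of characteristic
$p>0$, and $X$ is a smooth projective variety over $k$ of dimension
$d\ge1$. We write
$$
f:X\longrightarrow A
$$
for its Albanese morphism, and $\hat A=\Pic^0(A)$. We assume that $X$
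has \emph{numerical dimension zero}, written $\kappa_\sigma(X)=0$.
This means that $K_X$ is pseudo-effective and that $h^0(X,mK_X+G)$ is
bounded as $m\to\infty$, for every divisor $G$.

By \cite[Thm.~1.1]{CHMS}, which extends a result of Nakayama \cite{Na}
to characteristic $p$, the class $K_X$ is then numerically equivalent
to its negative part $N$. This is the effective $\bR$-divisor whose
coefficient along a prime divisor $\Gamma$ is
\begin{equation}\label{eqn:sigma}
\lim_{\varepsilon\to0^+}\,
\inf\{\mult_\Gamma(D)\mid D\ge0,\ D\equiv K_X+\varepsilon G\},
\end{equation}
where $G$ is any ample divisor. We put
$$
U:=X\setminus\Supp(N).
$$
A $\bQ$-divisor or an invertible sheaf on $X$ will be called
\emph{saturated} if it is big, and every effective $\bQ$-divisor in
its numerical class contains $\Supp(N)$.

\smallskip

Our first result is an asymptotic extension theorem. It takes the
place of the $F$-regularity assumption.

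\begin{theorem}\label{thm:extension}
Let $C$ be a smooth projective curve, $c\in C$, and
$S:=X\times\{c\}$. Let $\cL$ be a big invertible sheaf on $X\times C$
such that $L:=\cL\vert_S$ is saturated. Denote by $W(m,j)$ the image of
the restriction map
$$
H^0(X\times C,\cL^m(jS))\longrightarrow H^0(X,L^m).
$$
Then $\lim_{m\to\infty}\dim W(m,am)/m^d$ exists for every integer
$a\ge0$, and is independent of $a$.
\end{theorem}

In characteristic zero, statements of this kind are obtained from
multiplier ideals and vanishing theorems, as in \cite{HM}. We count
sections instead. The proof compares the second-order effect of the
Frobenius morphism on $X\times C$ with its effect on a sequence of
ideal sheaves on $X\times\bP^1$.

\smallskip

From this we derive our main result.

\begin{theorem}\label{thm:product}
There exist a normal projective variety $Y$ birational to $X$, and an
abelian variety $B$ acting faithfully on $Y$, such that $f$ induces a
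morphism $\psi:Y\to A$ which is equivariant for an isogeny $B\to A$.
Thus
$$
Y\cong B\times^HF\quad\text{and}\quad Y\times_AB\cong B\times F,
$$
where $H$ is the kernel of that isogeny, and $F$ is the
scheme-theoretic fiber of $\psi$ at the origin.

Moreover, $f_*\cO_X=\cO_A$, and both $X$ and the generic fiber of $f$
have Kodaira dimension zero.
\end{theorem}

In particular, all closed fibers of $\psi$ are isomorphic. The last
assertions are consequences of the product structure; the generic
fiber is regarded there as a regular variety over $k(A)$.

As in \cite{FZ}, we twist a line bundle by the Poincar\'e bundle and
study its direct images. The deduction of isotriviality from
numerical flatness goes back to \cite{Ca,PZ}, and the use of the
relative Frobenius trace follows \cite{Pa}. In our setting, the line
bundle is not ample in general, and its section ring is not assumed to
be finitely generated. We show that the top piece of the
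Harder--Narasimhan filtration of one direct image already defines a
birational map.

\smallskip

We do not prove Theorem \ref{thm:product} under the sole assumption
$\kappa(X)=0$. The abundance conjecture predicts that this implies
$\kappa_\sigma(X)=0$; for threefolds with $p>42$, this holds by
\cite{HX,BWX}.

\smallskip

On a minimal model, the action is regular. This gives Kawamata's
decomposition theorem with no condition on $F$-singularities:

\begin{theorem}\label{thm:canonical}
Let $V$ be a normal projective variety with canonical singularities
and $K_V\equiv0$. Assume that there is a birational morphism
$\pi:X\to V$, where $X$ is smooth and projective. Then
$\kappa_\sigma(X)=0$, and $f$ factors through $V$. The reduced neutral
component $B_V$ of $\Aut(V)$ is an abelian variety, the induced
homomorphism $B_V\to A$ is an isogeny, and
$$
V\times_AB_V\cong B_V\times F_V,
$$
where $F_V$ is the fiber of $V\to A$ at the origin. Also,
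$K_V\sim_\bQ0$.
\end{theorem}

Each of the next three sections proves one theorem, and Section
\ref{sec:examples} comments on the hypotheses. All statements may be
checked over a larger algebraically closed field; for the existence of
$Y$ and $B$, one spreads out and specializes. So \emph{we assume from
now on that $k$ is uncountable}. We denote by $\Fr$ the absolute
Frobenius morphism and, for $q=p^e$, by $I^{[q]}$ the ideal generated
by the $q$-th powers of the elements of an ideal $I$.

\section{Proof of Theorem \ref{thm:extension}}
\label{sec:proof1}

We first record the properties of $N$ that will be needed.

\begin{lemma}\label{lem:negative}
{\rm (i)} The only effective $\bR$-divisor numerically equivalent to
$K_X$ is $N$. A numerically trivial $\bR$-divisor which is effective
on $U$ is zero. In particular, $N$ is a $\bQ$-divisor and $\cO(U)=k$.

\smallskip

\noindent
{\rm (ii)} If $G$ is ample, then $G+sN$ is saturated for all integers
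$s\gg0$.

\smallskip

\noindent
{\rm (iii)} Let $L$ be saturated. Then every $\bQ$-divisor $D\equiv L$
which is effective on $U$ is effective. Hence $L+N$ is saturated, and
$H^0(U,L)=H^0(X,L)$ if $L$ is an invertible sheaf.
\end{lemma}

\begin{proof}
(i) If $D\equiv K_X$ is effective, then $D\ge N$ by
(\ref{eqn:sigma}). As $D-N\equiv0$, we get $D=N$. If $D'\equiv0$ is
effective on $U$, then this applies to $N+\varepsilon D'$ for small
$\varepsilon>0$, so that $D'=0$. Thus the components of $N$ are
numerically independent, which implies the rationality of $N$.

(ii) follows from (\ref{eqn:sigma}) with $\varepsilon=1/s$.

(iii) Choose an effective $\bQ$-divisor $D_0\equiv L$. If $D$ is not
effective, then the last effective divisor on the segment from $D_0$
to $D$ is rational and misses some component of $N$, a contradiction.
The remaining assertions follow from the first one.
\end{proof}

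Next, let $(W_m)$ be a graded linear series on a projective variety of
dimension $n$, with base ideals $\fb(W_m)$. We call it
\emph{birational} if $W_m$ defines a birational map onto its image for
all $m\gg0$. Let $\deg(W_m)$ be the degree of that image, that is, the
self-intersection number of the moving part of $W_m$. By
\cite[Thms.~2.13, 3.5]{LM}, which hold in any characteristic, the
following limits exist and are equal:
\begin{equation}\label{eqn:volume}
\vol(W_\bullet):=\lim_{m\to\infty}\frac{\dim W_m}{m^n}
=\lim_{m\to\infty}\frac{\deg(W_m)}{n!\,m^n}.
\end{equation}

\begin{lemma}\label{lem:volume}
Let $W_\bullet\subset W'_\bullet$ be birational graded linear series.
Assume that each $\fb(W'_m)$ is contained in a sum of ideals $\fc$,
each of which satisfies $\fc^l\subset\fb(W_{lm})$ for some $l\ge1$.
Then $\vol(W_\bullet)=\vol(W'_\bullet)$.
\end{lemma}

\begin{proof}
Fix $m\gg0$. We may take finitely many ideals $\fc$ and a common $l$.
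On a normal birational model where all these ideals become invertible,
we have $\fb(W'_m)^l\subset\fb(W_{lm})$, as can be checked at the
prime divisors. Since moving parts are nef, this yields
$l^n\deg(W'_m)\le\deg(W_{lm})$. Now apply (\ref{eqn:volume}).
\end{proof}

The next lemma computes the effect of a twist by a vector bundle. For
complete linear series, the form $\gamma$ plays the role of the
positive intersection product of \cite{BFJ}.

\begin{lemma}\label{lem:twist}
Let $P$ be a smooth projective variety of dimension $n\ge2$. Let $M$
be an invertible sheaf and $(\fa_m)_{m\ge1}$ a sequence of ideal
sheaves with $\fa_m\fa_{m'}\subset\fa_{m+m'}$. Put $\cM_m:=\fa_mM^m$,
and assume that $\cM_1$ contains an ample invertible sheaf. Then there
is a homomorphism $\gamma:\Pic(P)\to\bR$ such that
\begin{equation}\label{eqn:twist}
h^0(\cM_m\otimes\cE)=\rk(\cE)\,h^0(\cM_m)
+\gamma(\det\cE)\,m^{n-1}+o(m^{n-1})
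\end{equation}
for every vector bundle $\cE$. It is non-negative on effective
divisors, and zero on numerically trivial ones. Moreover, for fixed
$q=p^e$,
\begin{equation}\label{eqn:frobenius}
h^0(\cM_m\otimes\Fr^e_*\cO_P)=q^nh^0(\cM_m)
+\frac{q^n-q^{n-1}}2\,\gamma(K_P)\,m^{n-1}+o(m^{n-1}).
\end{equation}
\end{lemma}

\begin{proof}
Choose an ample $G_0$ and a non-zero
$s\in H^0(\cM_1\otimes G_0^{-1})$. Call a prime divisor $T$
\emph{good} if $s$ does not vanish identically on $T$, and $T$
contains no associated point of any $\cO_P/\fa_m$. This amounts to
avoiding countably many points of the scheme $P$. For good $T$, the
images of the $H^0(\cM_m)$ in $H^0(T,M^m)$ form a birational series.
So their dimensions satisfy $r(m)=v_Tm^{n-1}+o(m^{n-1})$ for some
$v_T$.

Consider an injective map $\varphi:\cE'\to\cE$ of vector bundles of
the same rank, such that the divisor of $\det(\varphi)$ is a good
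prime divisor $T$. We claim that
\begin{equation}\label{eqn:step}
h^0(\cM_m\otimes\cE)-h^0(\cM_m\otimes\cE')=v_Tm^{n-1}+o(m^{n-1}).
\end{equation}
The cokernel $\cQ$ of $\varphi$ is a torsion-free sheaf of rank one on
$T$. Since $\det(\varphi)$ is not a zero divisor modulo $\fa_m$, we
have $\varphi^{-1}(\fa_m\cE)=\fa_m\cE'$. Hence the left-hand side of
(\ref{eqn:step}) is the dimension of the image of
$H^0(\cM_m\otimes\cE)$ in $H^0(M^m\otimes\cQ)$.

For $l\gg0$, there is a section $u$ of $G_0^l\otimes\cE$ with non-zero
image in $G_0^l\otimes\cQ$. There is also a map
$\lambda:\cE\to G_0^l$ whose restriction to $T$ is non-zero and
factors through $\cQ$. Multiplication by $s^lu$ and contraction with
$s^l\lambda$ show that the above dimension lies between $r(m-l)$ and
$r(m+l)$. This proves the claim.

Every divisor is linearly equivalent to a difference of two good prime
divisors. So (\ref{eqn:step}) yields (\ref{eqn:twist}) in rank one,
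for a homomorphism $\gamma$ such that $\gamma(T)=v_T$.

Now let $\cE$ have rank $r$. Choose $G$ so that $\cE\otimes G$
generates $1$-jets at every point and has an ample determinant. Let
$\varphi:(G^{-1})^{\oplus r}\to\cE$ be very general. By a dimension
count, the divisor $T$ of $\det(\varphi)$ is smooth where $\varphi$
has corank one, and the locus of larger corank has codimension at
least $4$ in $P$. Thus $T$ is normal; it is also connected, being
ample. So $T$ is a good prime divisor, and (\ref{eqn:twist}) follows
from (\ref{eqn:step}).

Clearly, $\gamma\ge0$ on effective divisors, and hence on ample ones.
If $D\equiv0$, then $G_0+lD$ is ample for all integers $l$, so that
$\gamma(D)=0$.

Finally, $\cF:=\Fr^e_*\cO_P$ is locally free of rank $q^n$, and its
dual is $\Fr^e_*(\omega_P^{1-q})$. As
$c_1(\Fr^e_*\cO_P(D))=c_1(\cF)+q^{n-1}D$ for every divisor $D$, we
obtain $2c_1(\cF)=(q^n-q^{n-1})K_P$. This gives (\ref{eqn:frobenius}).
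\end{proof}

We turn to Theorem \ref{thm:extension}. Put $Z:=X\times C$, and let
$g$ be the genus of $C$. The spaces $W(m,j)$ are defined for all
integers $j$, and satisfy
$$
W(m,j)\,W(m',j')\subset W(m+m',j+j').
$$
Also, $W(m,j)\subset W(m,j+i)$ for $i\ge2g$, since $\cO_C(ic)$ is then
globally generated.

\smallskip

\noindent
\emph{Step 1: reductions.}
As $\cL$ is big and $S$ is nef, some power of $\cL$ contains a very
ample invertible sheaf $\cG$, the inclusion being non-zero on $S$. So
the series $(W(m,am))_m$ is birational for every $a\ge0$, and the
limits exist. Fix $a\ge1$. Let $v_0$ and $v_1$ be the limits
corresponding to $0$ and $a$. Then $v_0\le v_1$; we assume that
$v_0<v_1$ and derive a contradiction.

Replacing $(\cL,a)$ with $(\cL^r,ra)$, we may assume that $\cL$ itself
contains $\cG$. We will only use that $\cG$ is ample and globally
generated.

Since $\cL$ is big, there is a non-zero $\sigma\in W(b,-i)$ for some
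$b,i\ge1$. Choose $q=p^e$ so that $\sigma$ has multiplicity at most
$q-2$ at every point of $X$, and put
$$
\rho:=\frac{q^{d+1}-q^d}2,\qquad\nu:=2g\rho+1.
$$
We may assume that
\begin{equation}\label{eqn:large}
i\ge q\nu.
\end{equation}
Indeed, pull back $\cL$ under the purely inseparable covering
$C'\to C$ of degree $p^h$, where $C'$ is smooth. The genus does not
change, and the new spaces satisfy $W(m,j)\subset W'(m,p^hj)$. So
$\sigma\in W'(b,-p^hi)$, and $v_1$ does not decrease if $a$ is
replaced with $p^ha$. Also, $u^{p^h}\in W(p^hm,0)$ for every
$u\in W'(m,0)$, so that $v_0$ is unchanged by Lemma \ref{lem:volume}.
It remains to take $h\gg0$.

Below, $\approx$ and $\gtrsim$ denote equality and inequality up to a
term $o(m^d)$.

\smallskip

\noindent
\emph{Step 2: a count on $Z$.}
Put $\cL_0:=\cL$, $\cL_1:=\cL(aS)$, and
$$
w(m):=\sum_{j=0}^{am}\dim W(m,j)
=h^0(\cL_1^m)-h^0(\cL_0^m)+\dim W(m,0).
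$$
For $\epsilon=0,1$, let $\gamma_\epsilon$ be the form given by Lemma
\ref{lem:twist} for the sheaves $\cL_\epsilon^m$. Applying
(\ref{eqn:twist}) to $\cO_Z(-S)$ gives $\gamma_\epsilon(S)=v_\epsilon$.

Let $\Gamma$ be a component of $N$. As $L$ is saturated, every section
of $\cL_\epsilon^m$ vanishes on $\Gamma\times C$. Hence
$\gamma_\epsilon(\Gamma\times C)=0$. Since
$K_Z\equiv N\times C+(2g-2)S$, it follows that
$\gamma_\epsilon(K_Z)=(2g-2)v_\epsilon$. By (\ref{eqn:frobenius}) and
the projection formula,
\begin{equation}\label{eqn:first}
w(qm)-q^{d+1}w(m)\approx
\rho\,\big((2g-2)(v_1-v_0)-2v_0\big)\,m^d.
\end{equation}

\smallskip

\noindent
\emph{Step 3: a sequence of ideals on $X\times\bP^1$.}
Let $\fb(m,j)\subset\cO_X$ be the base ideal of $W(m,j)$, and put
$$
\fa(m,j):=\sum_{m'\ge m,\ j'\le j}\fb(m',j'),\qquad
\overline W(m,j):=H^0(X,\fa(m,j)L^m).
$$
These ideals decrease with $m$, increase with $j$, and satisfy
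$$
\fa(m,j)\,\fa(m',j')\subset\fa(m+m',j+j').
$$

Let $P:=X\times\bP^1$, with affine coordinate $y$ on $\bP^1$. Let
$\fa_m\subset\cO_P$ be the ideal which equals
$\bigoplus_{j\ge0}\fa(m,j)y^j$ on $X\times\bA^1$, and the pull-back of
$\bigcup_j\fa(m,j)$ away from $y=0$. Put
$\cM_m:=\fa_m\,(L\boxtimes\cO(a))^m$. Then
$$
H^0(P,\cM_m)=\bigoplus_{j=0}^{am}\overline W(m,j)\,y^j.
$$
We denote the dimension of this space by $\overline w(m)$.

Let $m'\ge m$, $j'\le j$, $j\ge0$ and $h>2g$. Then $hm'j-hmj'$ is a
non-negative multiple of $h$, and hence
$$
\fb(m',j')^{hm'}\subset\fb(m',j')^{hm}\subset\fb(hmm',hmj')
\subset\fb(hm'm,hm'j).
$$
So Lemma \ref{lem:volume} applies to the birational series
$\bigoplus_{j=0}^{am}W(m,j)y^j\subset H^0(P,\cM_m)$. It also applies
on $X$, for $j=0$ and for $j=am$. This yields
\begin{equation}\label{eqn:close}
0\le\overline w(m)-w(m)=o(m^{d+1}),
\end{equation}
\begin{equation}\label{eqn:ends}
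\dim\overline W(m,0)\approx v_0m^d,\qquad
\dim\overline W(m,am)\approx v_1m^d.
\end{equation}

The sheaf $\cM_1$ contains $\cG\vert_S\boxtimes\cO(a)$, which is
ample. Let $\gamma$ be the form given by Lemma \ref{lem:twist}. Then
$\gamma(X\times\{\infty\})=v_1$ by (\ref{eqn:ends}). As
$K_P\equiv N\times\bP^1-2\,X\times\{\infty\}$, we get
$\gamma(K_P)\ge-2v_1$. So the bundle $\cF:=\Fr^e_*\cO_P$ satisfies
\begin{equation}\label{eqn:second}
h^0(\cM_m\otimes\cF)\gtrsim q^{d+1}\,\overline w(m)-2\rho v_1m^d.
\end{equation}

\smallskip

\noindent
\emph{Step 4: additional sections.}
Since $\fa_m^{[q]}\subset\fa_{qm}$, we have
$H^0(\cM_m\otimes\cF)\subset H^0(\cM_{qm})$. We use $\sigma$ to bound
the codimension of this subspace from below.

Choose a very ample $E$ on $X$ such that $E^q\otimes L^{-b}$ is very
ample. Multiplying $\sigma$ by a section of the latter sheaf having a
smooth divisor, we obtain $\sigma'\in H^0(X,E^q)$ of multiplicity less
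than $q$ everywhere. The fiber of $\cF$ at a point $x$ is
$\cO_{P,x}/\fm_x^{[q]}$, and $\fm_x^{[q]}\subset\fm_x^q$. Hence the
map $u\mapsto\sigma'u^q$ identifies $\pr_1^*E^{-1}$ with a subsheaf of
$\cF$ which is locally a direct summand.

By (\ref{eqn:large}), we have
$\fb(b,-i)\,\fa(m,j+\nu)^q\subset\fa(qm,qj)$. So the same formula
defines an injective semilinear map
$$
\bigoplus_{j=0}^{am}H^0\big(X,\fa(m,j+\nu)L^m\otimes E^{-1}\big)\,y^j
\longrightarrow H^0(P,\cM_{qm}).
$$
By the direct summand property, the image of $u$ lies in
$H^0(\cM_m\otimes\cF)$ if and only if
$u\in H^0(\cM_m\otimes\pr_1^*E^{-1})$. Put
$n(m,j):=h^0(\fa(m,j)L^m\otimes E^{-1})$, a non-decreasing function of
$j$. Then
\begin{align*}
\overline w(qm)-h^0(\cM_m\otimes\cF)
&\ge\sum_{j=0}^{am}\big(n(m,j+\nu)-n(m,j)\big)\\
&\ge\nu\,\big(n(m,am)-n(m,\nu)\big).
\end{align*}

For some $l$, the sheaf $\fa(l,0)L^l\otimes E^{-1}$ has a non-zero
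section. Therefore,
$$
n(m,am)\ge\dim W(m-l,a(m-l))\approx v_1m^d.
$$
Multiplication by $\sigma$ and by a section of $E$ gives
$$
n(m,\nu)\le\dim\overline W(m+b,0)\approx v_0m^d.
$$
Together with (\ref{eqn:second}), this shows that
\begin{equation}\label{eqn:third}
\overline w(qm)-q^{d+1}\,\overline w(m)\gtrsim
\big(\nu(v_1-v_0)-2\rho v_1\big)\,m^d.
\end{equation}

Put $\delta:=\overline w-w$. Subtracting (\ref{eqn:first}) from
(\ref{eqn:third}), we obtain
$$
\delta(qm)-q^{d+1}\delta(m)\gtrsim(\nu-2g\rho)(v_1-v_0)\,m^d
=(v_1-v_0)\,m^d.
$$
So $\delta(m)/m^{d+1}$ is strictly increasing along
$m_0,qm_0,q^2m_0,\ldots$ when $m_0$ is large. But it is non-negative
and tends to $0$, by (\ref{eqn:close}). This contradiction proves
Theorem \ref{thm:extension}.

\section{Proof of Theorem \ref{thm:product}}
\label{sec:proof2}

Every birational self-map $\phi$ of $X$ induces an automorphism
$\bar\phi$ of the variety $A$, such that $f\circ\phi=\bar\phi\circ f$.
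Also, every numerically trivial invertible sheaf has a positive power
in $f^*\hat A$. So there exist $r_0\ge1$ and $\alpha\in\hat A$ such
that
\begin{equation}\label{eqn:alpha}
\omega_X^{r_0}\cong\cO_X(r_0N)\otimes f^*\alpha.
\end{equation}

\begin{lemma}\label{lem:birational}
{\rm (i)} Every birational self-map $\phi$ of $X$ restricts to an
isomorphism between open subsets of $U$ whose complements in $U$ have
codimension at least $2$. In particular, $\phi$ acts on $\Pic(U)$.

\smallskip

\noindent
{\rm (ii)} Let $Y$ be a normal projective variety birational to $X$.
Then the reduced neutral component $B$ of $\Aut(Y)$ is an abelian
variety. It acts on $A$ by translations, through a homomorphism
$B\to A$ with finite kernel.
\end{lemma}

\begin{proof}
(i) Let $t_1,t_2:T\to X$ be the projections from the normalization of
the graph of $\phi$. Then $K_T\sim t_2^*K_X+E$, where $E$ is effective
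and contains all $t_2$-exceptional divisors. By (\ref{eqn:alpha}) and
the equality $ft_2=\bar\phi ft_1$, the effective divisor
$t_{1*}(t_2^*N+E)$ is numerically equivalent to $K_X$. So it equals
$N$, by Lemma \ref{lem:negative} (i). Thus $\phi$ takes every prime
divisor meeting $U$ to a prime divisor meeting $U$. The same holds for
$\phi^{-1}$.

(ii) If $B$ has a non-trivial connected affine algebraic subgroup,
then $Y$ is birational to a product with $\bP^1$, see \cite{Ma}. Then
$X$ is covered by curves of negative $K_X$-degree, which is
impossible. So $B$ is an abelian variety by Chevalley's theorem. Now
apply the Nishi--Matsumura theorem to the smooth locus of $Y$, whose
Albanese variety is $A$.
\end{proof}

We now construct birational self-maps. Choose a smooth projective
curve $C$ and a morphism $\beta_0:C\to\hat A$ whose image lies in no
translate of a proper closed subgroup. Let $\cP$ be the Poincar\'e
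sheaf on $A\times\hat A$, and $Z:=X\times C$. If $G$ is ample on $X$
and $G'$ has large degree on $C$, then
$$
\pr_1^*G\otimes(f\times\beta_0)^*\cP\otimes\pr_2^*G'
$$
is ample on $Z$. Let $\cG$ be a very ample power of it. Choose $s>0$
such that $sN$ is integral, and the restrictions $\cL_c$ of
$$
\cL:=\cG(sN\times C)
$$
to the fibers $X\times\{c\}$ are saturated (Lemma \ref{lem:negative}
(ii)). Put
$$
m:=4d+1,\qquad\cD:=\omega_{Z/C}\otimes\cL^m,\qquad\cE:=\pr_{2*}\cD.
$$
For all $c\in C$ and $l\ge1$, the fiber of $\pr_{2*}(\cD^l)$ at $c$
injects into $H^0(X,\cD_c^l)$.

By \cite[Thm.~2.7]{La1}, we may replace $C$ with a finite covering so
that the Harder--Narasimhan factors of $\cE$ are strongly semistable.
After a further covering, their slopes are integers. The sheaf $\cG$
is still ample, and its global sections still embed every fiber. Let
$S$ denote a fiber, and put
$$
\tau:=\sup\{t\in\bR\mid c_1(\cL)-tS\text{ is big}\}.
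$$
Then $0<\tau<\infty$. Let $\cS\subset\cE$ be the step of the
Harder--Narasimhan filtration made of the factors of slope at least
$m\tau$. At this point, $\cS$ might be zero.

\begin{lemma}\label{lem:slope}
Every non-zero subsheaf of $\pr_{2*}(\cD^l)$ has slope at most
$lm\tau$.
\end{lemma}

\begin{proof}
Let $\mu$ be the slope. Pull back the subsheaf under the purely
inseparable covering of $C$ of degree $q$. By Riemann--Roch, the
result has a non-zero section after a twist of degree
$-j$, where $j:=\lfloor q\mu\rfloor-g$ and $g$ is the genus of $C$.
Push the corresponding divisor forward to $Z$, and divide by $q$. We
obtain an effective $\bQ$-divisor
$$
\Delta\equiv lm\,c_1(\cL)+l\,N\times C-(j/q)S.
$$
Lemma \ref{lem:negative} (iii), applied on a general fiber, gives
$\Delta\ge l\,N\times C$. So $lm\,c_1(\cL)-(j/q)S$ is
pseudo-effective, and hence $j/q\le lm\tau$. Now let $q\to\infty$.
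\end{proof}

\begin{lemma}\label{lem:separation}
For every $c\in C$, the linear system $\cS_c\subset H^0(X,\cD_c)$ has
no base point in $U$, and separates points and tangent vectors of $U$.
\end{lemma}

\begin{proof}
Let $\xi\subset U$ be a subscheme of length $2$, and $\lambda$ a
non-zero linear form on $H^0(\xi,\cD_c\vert_\xi)$. It suffices to show
that $\lambda$ does not vanish on $\cS_c$. We use the notation
$W(\cdot,\cdot)$ of Theorem \ref{thm:extension}, with
$S=X\times\{c\}$.

Choose positive integers $j,r$ such that $t:=j/r<\tau$, and $mt$
exceeds all Harder--Narasimhan slopes of $\cE/\cS$. Choose $b_0\ge0$
such that $\omega_{Z/C}\otimes\cG^b$ is globally generated for
$b\ge b_0$. For large $q=p^e$, write
$$
mq=2hr+b,\qquad b_0\le b<b_0+2r.
$$
Choose $u_0\in H^0(Z,\omega_{Z/C}\otimes\cL^b)$ which is invertible
along $\xi\times\{c\}$.

The trace of the relative Frobenius morphism of $Z/C$ gives a map
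$$
\pr_{2*}(\omega_{Z/C}\otimes\cL^{mq})\longrightarrow\Fr^{e*}\cE.
$$
On the fibers at $c$, it is induced by the trace
$$
\Tr:H^0(X,\omega_X\otimes\cL_c^{mq})\longrightarrow H^0(X,\cD_c).
$$
Let $u_1,u_2\in W(hr,-hj)$. Then $u_0u_1u_2$ lifts to a section of
$\omega_{Z/C}\otimes\cL^{mq}(-2hjS)$, which is mapped to a section of
$(\Fr^{e*}\cE)(-2hj\,c)$. For large $q$, the integer $2hj=t(mq-b)$
exceeds all slopes of $\Fr^{e*}(\cE/\cS)$. So this section lies in
$(\Fr^{e*}\cS)(-2hj\,c)$, and hence
\begin{equation}\label{eqn:trace}
\Tr(u_0u_1u_2)\in\cS_c.
\end{equation}

Trivialize $\cL_c$ near $\xi$, and put $R:=\cO_X/I_\xi^{[q]}$. Via
Frobenius, this is a free $\cO_\xi$-module of rank $q^d$. By duality,
$(u_1,u_2)\mapsto\Tr(u_0u_1u_2)\vert_\xi$ is a perfect
$\cO_\xi$-bilinear pairing on $R$. Its composite with $\lambda$ is
therefore a bilinear form of rank at least $q^d$.

Let $x,x'$ be the points of $\xi$, possibly equal. Then $I_\xi^{[q]}$
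contains $\fm_x^{dq}\fm_{x'}^{dq}$. Since $W(1,0)$ embeds $U$, and
$hr\ge2dq$ for large $q$, the map $W(hr,0)\to R$ is surjective.

Now apply Theorem \ref{thm:extension} to the big sheaf $\cL^r(-jS)$,
with $a=j$. It shows that $W(hr,-hj)$ has codimension $o(q^d)$ in
$W(hr,0)$. Its image in $R$ then has codimension $o(q^d)$ as well. For
large $q$, this image cannot be totally isotropic for a form of rank
at least $q^d$. In view of (\ref{eqn:trace}), this completes the
proof.
\end{proof}

Fix $c_0\in C$ and put $D:=\cD_{c_0}$; this sheaf is saturated by
Lemma \ref{lem:negative} (iii). By construction,
$\cD_c\cong D\otimes f^*\beta(c)$, where $\beta:C\to\hat A$ is a
morphism whose image lies in no translate of a proper closed subgroup.

\begin{lemma}\label{lem:maps}
For every $c\in C$, there is a birational self-map $\phi_c$ of $X$
such that $\phi_c^*(D\otimes f^*\beta(c))=D$ in $\Pic(U)$.
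\end{lemma}

\begin{proof}
By the two preceding lemmas, $\cS$ is non-zero and strongly
semistable, of integer slope $m\tau$. Twist $\cD$ by a sheaf of degree
$-m\tau$ on $C$. Then $\cS$ is numerically flat, and all subsheaves of
$\pr_{2*}(\cD^l)$ have degree at most $0$.

Let $\cR_l\subset\pr_{2*}(\cD^l)$ be the image of $\cS^{\otimes l}$.
It is nef, so it has degree $0$ and is numerically flat. It is also a
subbundle, since otherwise it would be contained in a subsheaf of
positive degree. Hence the fiber $R_c$ of the algebra
$\bigoplus_l\cR_l$ at $c$ is the subalgebra of
$\bigoplus_lH^0(X,\cD_c^l)$ generated by $\cS_c$.

The numerically flat bundles on $C$ form a Tannakian category, and
every point of $C$ defines a fiber functor on it, see
\cite[Sec.~5]{La2}. On the Tannakian subcategory generated by $\cS$,
any two of these functors are isomorphic. Indeed, their isomorphisms
form a torsor under an affine group scheme of finite type over $k$,
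see \cite[Thm.~3.2]{DM}. This subcategory contains all $\cR_l$ and the
multiplication maps between them. So $R_{c_0}\cong R_c$ as graded
algebras.

By Lemma \ref{lem:separation}, the natural map $U\to\Proj(R_c)$ is a
birational morphism, and it pulls back $\cO(1)$ to $\cD_c\vert_U$. So
the isomorphism $\Proj(R_{c_0})\cong\Proj(R_c)$ induces the desired
map $\phi_c$.
\end{proof}

\begin{lemma}\label{lem:model}
There is a normal projective variety $Y$ containing $U$ as an open
subset, with a morphism $\psi:Y\to A$ extending $f\vert_U$ and an
invertible sheaf $M$, such that every $\phi_c$ is an automorphism of
$Y$ and satisfies
$$
\phi_c^*(M\otimes\psi^*\beta(c))\cong M.
$$
\end{lemma}

\begin{proof}
Consider the quasi-coherent sheaf $\cV':=(f\vert_U)_*(D\vert_U)$ on
$A$. Let $\cV\subset\cV'$ be the sum of the images of all maps
$\theta\to\cV'$, where $\theta\in\hat A$. Such a map is a section of
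$D\otimes f^*\theta^{-1}$ over $U$, and this section extends to $X$ by
Lemma \ref{lem:negative} (iii). So $\cV\subset f_*D$, and hence $\cV$
is coherent.

As $\cV$ contains the global sections of $D$, Lemma
\ref{lem:separation} shows that evaluation defines an injective
morphism $U\to\bP(\cV)$ over $A$, birational onto the closure of its
image. Let $Y$ be the normalization of that closure, and $M$ the
pull-back of $\cO(1)$. By Zariski's main theorem, $U\to Y$ is an open
immersion.

By Lemmas \ref{lem:birational} (i) and \ref{lem:maps}, the map
$\phi_c$ induces an isomorphism
$\bar\phi_c^*(\cV'\otimes\beta(c))\cong\cV'$, compatible with
evaluation. By the definition of $\cV$, it restricts to an isomorphism
$\bar\phi_c^*(\cV\otimes\beta(c))\cong\cV$. This yields an automorphism
of $\bP(\cV)$ over $\bar\phi_c$, which extends $\phi_c$ and pulls back
$\cO(1)\otimes\beta(c)$ to $\cO(1)$.
\end{proof}

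We can now finish the proof of Theorem \ref{thm:product}. Let $B$ be
the reduced neutral component of $\Aut(Y)$. By Lemma
\ref{lem:birational} (ii), it is an abelian variety, and $\psi$ is
equivariant for a homomorphism $B\to A$ with finite kernel. By the
theorem of the square, the morphism
$$
\varphi_M:B\longrightarrow\Pic(Y),\quad
b\longmapsto b^*M\otimes M^{-1}
$$
is a homomorphism. So its image is an abelian variety.

The scheme $\Aut(Y)$ has countably many components, while $C$ is
uncountable. Hence there is $c_1\in C$ such that
$b_c:=\phi_c\phi_{c_1}^{-1}$ lies in $B$ for infinitely many $c$. Since
translations act trivially on $\hat A$, Lemma \ref{lem:model} gives
$$
\varphi_M(b_c)=\psi^*\big(\beta(c_1)\otimes\beta(c)^{-1}\big).
$$
So the right-hand side lies in $\varphi_M(B)$ for infinitely many $c$,
and hence for all $c$. It follows that $\varphi_M(B)$ contains
$\psi^*\hat A$. Moreover, $\psi^*$ is injective on the points of
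$\hat A$, since so is the map $\hat A\to\Pic(U)$ by Lemma
\ref{lem:negative} (i). Thus $\dim B\ge\dim A$, and $B\to A$ is an
isogeny.

The map $(b,y)\mapsto(b\cdot y,b)$ is then an isomorphism
$B\times F\to Y\times_AB$. Taking quotients by $H$ gives
$Y\cong B\times^HF$.

\smallskip

It remains to prove the last assertions. The variety
$A':=\Spec(\psi_*\cO_Y)$ is the normalization of $A$ in $k(X)$, and
hence equals $\Spec(f_*\cO_X)$. The group $B$ acts on $A'$ with orbits
of dimension $\dim A$, so transitively. Thus $A'$ is an abelian
variety, and the universal property of $f$ gives $A'=A$.

Let $Y_0\subset Y$ be the complement of the divisorial components of
$Y\setminus U$. Then $Y_0\setminus U$ has codimension at least $2$,
and $Y_0$ is $B$-stable by Lemma \ref{lem:birational} (i). By
(\ref{eqn:alpha}), we have $\omega^{r_0}\cong\psi^*\alpha$ on the
smooth locus of $Y_0$. The canonical sheaf is $B$-linearized, so that
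its pull-back under an orbit map is trivial. Hence $\alpha$ becomes
trivial on $B$, and is therefore torsion. This shows that
$K_X\sim_\bQ N$, and $\kappa(X)=0$ by Lemma \ref{lem:negative} (i).

Finally, let $F_0:=F\cap Y_0$, and let $\eta$ be the generic point of
$A$. The morphism $B\times F_0\to Y_0$ is finite and flat, and
$\cO(Y_0)=\cO(U)=k$. So $\cO(F_0)$ is integral over $k$, by the
Cayley--Hamilton theorem. By flat base change,
$$
\cO(U_\eta)=\cO((Y_0)_\eta)\subset\cO(F_0)\otimes_kk(B).
$$
Hence $\cO(U_\eta)$ is algebraic over $k(A)$, and so equals $k(A)$. As
$K_{X_\eta}\sim_\bQ N\vert_{X_\eta}$, this gives $\kappa(X_\eta)=0$.

\section{Proof of Theorem \ref{thm:canonical}}
\label{sec:proof3}

Write $K_X=\pi^*K_V+E$, where $E$ is effective and exceptional. Let
$rK_V$ be Cartier. Given a divisor $G$ on $X$, choose a Cartier
divisor $G'$ on $V$ such that $G+iK_X\le\pi^*G'$ for $0\le i<r$. Then
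$$
h^0(X,(lr+i)K_X+G)\le h^0(V,lrK_V+G').
$$
The right-hand side is bounded, since numerically trivial invertible
sheaves form a bounded family. So $\kappa_\sigma(X)=0$, and $N=E$ by
Lemma \ref{lem:negative} (i). By Section \ref{sec:proof2}, we have
$K_X\sim_\bQ E$, and hence $K_V\sim_\bQ0$.

Let $B$ be as in Theorem \ref{thm:product}. We claim that every
$b\in B$ is an automorphism of $V$. The divisible group $B(k)$ acts on
the finitely generated abelian group $\Pic(U)/f^*\hat A$, whose
automorphism group is residually finite. So this action is trivial.

Let $t_1,t_2:T\to X$ be the projections from the normalized graph of
$b$, and let $G$ be an ample divisor on $V$. By the preceding
paragraph,
$$
t_2^*\pi^*G-t_1^*\pi^*G\equiv\Xi,
$$
where $\Xi$ is a Cartier divisor supported outside the common open
subset given by Lemma \ref{lem:birational} (i). Since $N$ is
$\pi$-exceptional, $\Xi$ is exceptional for both $\pi t_1$ and
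$\pi t_2$. Moreover, $\Xi$ is $\pi t_1$-nef, and $-\Xi$ is
$\pi t_2$-nef. Hence $\Xi=0$ by the negativity lemma
\cite[Lem.~3.39]{KM}. So $\pi t_1$ and $\pi t_2$ contract the same
curves, which proves the claim.

Consider the closure in $B\times V\times V$ of the graph of the
rational action of $B$. Over a dense open subset $B'\subset B$, it is
flat with integral fibers, and these are the graphs of the above
automorphisms. This gives an injective morphism $B'\to\Aut(V)$, so
that $\dim B_V\ge\dim A$. By Lemma \ref{lem:birational} (ii), $B_V$ is
an abelian variety and $B_V\to A$ is an isogeny.

We now use a theorem of Brion \cite[Thm.~2]{Br}: a normal
quasi-projective variety with a faithful action of an abelian variety
has an equivariant morphism to the quotient of that abelian variety by
a finite subgroup scheme. Let $\chi:V\to A''$ be such a morphism for
$B_V$. Then $\chi\circ\pi=h\circ f$ for a surjective morphism
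$h:A\to A''$, which is finite since $\dim A=\dim A''$. So $f$ is
constant on the fibers of $\pi$, as these are connected. Hence $f$
factors through a morphism $V\to A$. This morphism is
$B_V$-equivariant, which yields $V\times_AB_V\cong B_V\times F_V$ as
before.

\section{Examples}
\label{sec:examples}

\begin{example}\label{ex:wild}
The isogeny in Theorem \ref{thm:product} cannot always be chosen
separable. Let $X$ be a quasi-hyperelliptic surface, in characteristic
$2$ or $3$ (see \cite{BM}). The generic fiber of $f$ is a regular curve
which is not smooth, and it is the same on every normal projective
model over $A$. If $H$ were \'etale, then so would be
$B\times F\to Y$. Thus $F$ would be a normal curve over $k$, and hence
smooth, a contradiction.

The fiber $F$ may also be non-reduced. This happens for a smooth
threefold with trivial canonical class in characteristic $3$, see
\cite[Sec.~14]{PZ} and \cite[Sec.~1]{FZ}.
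\end{example}

\begin{example}\label{ex:blowup}
One cannot take $Y=X$ in general. Let $X$ be the blow-up of an abelian
surface $A$ at a point. Then $N$ is the exceptional curve, and no
abelian variety acts non-trivially on $X$. Here one may take $Y=A$.
The translations preserve $U$ only up to a subset of codimension $2$,
as in Lemma \ref{lem:birational}.
\end{example}

\begin{example}\label{ex:sextic}
The varieties of Theorem \ref{thm:canonical} need not be $F$-pure. Let
$p=2$ and $f_3:=x_1^3+\cdots+x_5^3$, and let $f_6$ be a general sextic
form in $x_1,\ldots,x_5$. Consider the hypersurface $V_1\subset\bP^5$
with equation
$$
x_0^3\,f_3+f_6=0.
$$
Its canonical sheaf is trivial. At a singular point, we have
$x_0^2f_3=0$. Since $(f_6=0)$ and $(f_3=f_6=0)$ are smooth in $\bP^4$,
the only singular point is $[1:0:\cdots:0]$.

The blow-up of this point is smooth, and the exceptional divisor has
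discrepancy $1$. So the singularity is terminal. It is not $F$-pure by
Fedder's criterion \cite{Fe}, as
$f_3+f_6\in(x_1^2,\ldots,x_5^2)$.

Let a cyclic group of order $3$ act on $V_1$ by scaling $x_0$, and
freely on an elliptic curve $E$ by translations. The quotient $V$ of
$E\times V_1$ has a non-trivial Albanese variety and satisfies the
assumptions of Theorem \ref{thm:canonical}, but it is not $F$-pure.
\end{example}

\end{document}
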